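\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\iu}{\mathbf{i}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Resolvent Row Sums and Dipolar Hopping:\\ Singular Continuous Spectrum at Strong Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

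\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model on $\Z^d$ with hopping of dipolar type, which decays like $|x|^{-d}$ and has zero angular mean. This decay is the borderline case of Anderson's localization argument, and Levitov predicted in 1989 that no amount of disorder localizes it. We prove this prediction for Cauchy disorder. In every dimension and at every sufficiently large disorder strength, the spectrum is almost surely purely singular continuous on the whole real line. The proof has parallels with the resolvent method of Fan, Mao, Wu and Xu for spectral graph matching. It follows one row sum of the resolvent across length scales, and shows that this row sum fluctuates too much for an eigenvalue to exist.
\end{abstract}

\tableofcontents

\section{Introduction}

Given a hopping kernel and a random potential, the localization problem asks whether a quantum particle stays near its starting point. Let $T$ act on $\ell^2(\Z^d)$ by convolution with a kernel $T(x)=\overline{T(-x)}$, and let $V$ be diagonal with i.i.d.\ entries. The Anderson Hamiltonian with disorder strength $\lambda>0$ is
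\begin{equation}\label{eq:H}
H=T+\lambda V.
\end{equation}
Anderson's argument for localization \cite{And58} requires $T(x)$ to decay faster than $|x|^{-d}$. Aizenman and Molchanov \cite{AM93} proved that if $|T(x)|\lesssim|x|^{-d-\eps}$, then $H$ has pure point spectrum for large $\lambda$.

The borderline decay is that of the dipole--dipole interaction. By a renormalization argument for resonant pairs of dipolar oscillators, Levitov \cite{Lev89,Lev90} predicted that it destroys localization however strong the disorder is. The states should instead be critical, that is, intermediate between localized and extended. We study this prediction in the following lattice model.

\begin{definition}[Dipolar model with Cauchy disorder]\label{def:model}
Let $d\ge1$. Let $\Omega\not\equiv0$ be a smooth function on the unit sphere of $\R^d$, with mean zero and $\Omega(-n)=\overline{\Omega(n)}$. Suppose that
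\[
T(x)=\frac{\Omega(x/|x|)}{|x|^d}\qquad\text{for all but finitely many }x\in\Z^d,
\]
and that the $V_x$ are i.i.d.\ with density $1/(\pi(1+v^2))$.
\end{definition}

Three examples are:
\begin{itemize}
\item aligned dipoles in $d=3$, with $T(x)=(|x|^2-3x_3^2)/|x|^5$;
\item planar dipoles in $d=2$, with $T(x)=(x_1^2-x_2^2)/|x|^4$;
\item the discrete Hilbert transform in $d=1$, with $T(x)=\iu/x$.
\end{itemize}

\begin{theorem*}[Informal statement]
For the model of Definition~\ref{def:model} and all large $\lambda$, the operator $H$ almost surely has no eigenvalues and no absolutely continuous spectrum.
\end{theorem*}

Thus the exponent $d$ in the Aizenman--Molchanov theorem is sharp. The rigorous results on power-law hopping known to us, up to the recent work of Jiang and Shi \cite{JS26a,JS26b}, prove localization. Continuous spectrum has been established on trees \cite{Kle98,AW13}, on a hyperbolic lattice \cite{BO26}, and, in a recent preprint, for weak disorder on $\Z^d$ with $d\ge3$ \cite{OAI26}. In those results the spectrum is absolutely continuous and the disorder is not arbitrarily strong. We know of no earlier model on $\Z^d$, with translation-invariant hopping and an i.i.d.\ potential of bounded density, that was proved to be delocalized at arbitrarily strong disorder. Our proof needs the Cauchy law, which was introduced in this setting by Lloyd \cite{Llo69}. It does not treat other single-site laws or small $\lambda$.

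The closest rigorous approach is the resonant delocalization criterion of Aizenman and Warzel \cite{AW16}, which needs a lower bound on tunneling amplitudes. With deterministic hopping such a bound is the main difficulty, because the medium may screen the direct hop. For isotropic kernels, screening is in fact expected to restore localization \cite{BM89}.

Our control of screening has parallels with the analysis of spectral graph matching by Fan, Mao, Wu and Xu \cite{FMWX19}. They use the Cauchy integral formula to turn a Cauchy-weighted spectral sum into resolvents at an imaginary shift. Their two matrices then interact through $R_A\mathbf JR_B$, where $\mathbf J$ is the all-ones matrix. This reduces the analysis to row sums $\e_k^\top R\one$ and total sums $\one^\top R\one$, which they handle by Schur complements and the Ward identity.

Here the Cauchy weight is the law of the potential, so integrating out a region gives it an imaginary shift. The block of $T$ between two distant cubes is close to a multiple of $\mathbf J$. As a result, the disorder in a distant cube multiplies the row sum at the origin by $1+\chi$, where $\chi$ is essentially the normalized total sum of that cube. In \cite{FMWX19} total sums concentrate, by a local law. We show that here they fluctuate by a fixed amount at every scale, so the logarithm of the row sum is a submartingale with unbounded fluctuations. An eigenvalue would impose an upper bound that such a process cannot obey.

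Several ingredients are borrowed. The spectral criterion is that of Simon and Wolff \cite{SW86}. Our Cayley transform leads to a unitary Anderson model, as studied in \cite{HJS09}. Lemma~\ref{lem:avg}(b) is a version of a weak-$L^1$ bound from \cite{AENSS06}. The row sums form an analytic martingale in the spirit of \cite{Gar88}. The recursion in Section~\ref{sec:trans} is a multiscale argument \cite{FS83}, in the form used by Gou\'er\'e \cite{Gou08} for continuum percolation.

\paragraph{Organization}
Section~\ref{sec:main} states the result. Section~\ref{sec:res} gives the resolvent representation, and Section~\ref{sec:tools} collects the tools. The main proof is in Section~\ref{sec:proof}. The transmission bounds on which it relies are proved in Section~\ref{sec:trans}.

\paragraph{Notation}
Let $\iu=\sqrt{-1}$ and $\Lambda_R=\Z^d\cap[-R,R]^d$. The standard basis vectors are $\e_x$. For $A\subset\Z^d$, let $\one_A$ be its indicator vector and $P_A$ the projection onto $\ell^2(A)$, and let $A^\circ=A\setminus\{0\}$. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. We write $a\lesssim b$ if $a\le Cb$. Unless stated otherwise, constants depend only on $T$.

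\section{Spectral type at strong disorder}\label{sec:main}

By Lemma~\ref{lem:symbol} below, $T$ is bounded, so $H$ is self-adjoint on the domain of $V$.

\begin{theorem}\label{thm:main}
Consider the model of Definition~\ref{def:model}. There is $\lambda_0=\lambda_0(T)$ such that for each $\lambda\ge\lambda_0$, almost surely, the spectrum of $H$ is $\R$ and is purely singular continuous.
\end{theorem}

\begin{corollary}[Escape from every finite set]
For $\lambda\ge\lambda_0$, almost surely, every $\psi\in\ell^2(\Z^d)$ and every finite $A$ satisfy
\[
\lim_{t\to\infty}\frac1t\int_0^t\|P_Ae^{-\iu t'H}\psi\|^2\,dt'=0 .
\]
\end{corollary}
\begin{proof}
The spectral measures $\langle\e_x,\one\{H\in\cdot\}\psi\rangle$ have no atoms. Apply Wiener's theorem.
\end{proof}

We use the form of the hopping only through the following property.

\begin{lemma}\label{lem:symbol}
On a neighborhood of $[-\pi,\pi]^d$, the symbol of $T$ is $\widehat T=\tau+\tau_0$. Here $\tau_0$ is smooth, and $\tau$ is real, nonconstant, homogeneous of degree zero and smooth away from $0$.
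\end{lemma}
\begin{proof}
Take a smooth radial $\beta$ supported in $\{1/2\le|x|\le2\}$ with $\sum_{j\in\Z}\beta(2^{-j}x)=1$ for $x\ne0$. Put $\psi(x)=\beta(x)\Omega(x/|x|)|x|^{-d}$, so that $\widehat\psi(0)=0$. Up to a trigonometric polynomial, Poisson summation gives
\[
\widehat T(k)=\sum_{j\ge0}\sum_{m\in\Z^d}\widehat\psi\big(2^j(k+2\pi m)\big).
\]
The terms with $m\neq0$ have a smooth sum, and $\sum_{j<0}\widehat\psi(2^jk)$ is also smooth. We may therefore take $\tau(k)=\sum_{j\in\Z}\widehat\psi(2^jk)$. This is the Fourier transform of the principal value of $\Omega(x/|x|)|x|^{-d}$. That distribution is not supported at the origin, so $\tau$ is nonconstant.
\end{proof}

\section{Resolvent representation}\label{sec:res}

For $\Im z\ge0$, define the Cayley transforms
\[
U(z)=(T-z+\iu\lambda)(T-z-\iu\lambda)^{-1},\qquad \omega_x=\frac{V_x+\iu}{V_x-\iu}.
\]
The $\omega_x$ are i.i.d.\ and uniform on the unit circle. For real $E$ the operator $U(E)$ is unitary. From its symbol, $U(E+\iu\eta)\to U(E)$ in norm as $\eta\downarrow0$, and
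\begin{equation}\label{eq:strict}
\|U(E+\iu\eta)\|^2\le1-c(E,\lambda)\,\eta\qquad(0<\eta\le1).
\end{equation}

For any bounded $U$ and diagonal $\omega$ with $I-U\omega$ invertible, define the \emph{response matrix} and the \emph{dressed matrix} of the pair $(U,\omega)$ by
\begin{align*}
M_\omega&=\omega(I-U\omega)^{-1}=(I-\omega U)^{-1}\omega,\\
U_\omega&=(I-U\omega)^{-1}U=U(I-\omega U)^{-1}=U+UM_\omega U .
\end{align*}
For $A\subset\Z^d$, let $\omega_A$ be the diagonal matrix with the random entries $\omega_x$ on $A$ and zeros elsewhere. We abbreviate $M_A=M_{\omega_A}$ and $U_A=U_{\omega_A}$, and say that $A$ is \emph{revealed}. A zero entry corresponds to the absorbing potential $V_x=-\iu$.

\begin{lemma}[Ward identity]\label{lem:ward}
Suppose $\xi$ vanishes on $\supp\omega$, and let $v=(I-\omega U)^{-1}\xi$. Then
\[
\sum_x(1-|\omega_x|^2)\,|(U_\omega\xi)(x)|^2+\|v\|^2-\|Uv\|^2=\|\xi\|^2 .
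\]
If $U$ and $\omega$ are contractions, the compression of $U_\omega$ to $(\supp\omega)^c$ has norm at most $\|U\|$.
\end{lemma}
\begin{proof}
We have $Uv=U_\omega\xi$, and the sum $v=\xi+\omega Uv$ is orthogonal. This gives the identity and also $\|v\|\ge\|\xi\|$, from which the norm bound follows.
\end{proof}

For $\Im z>0$, let $s(z)$ be the $(0,0)$ entry of the dressed matrix of $U(z)$ when every site except the origin is revealed. It does not depend on $V_0$, and $|s(z)|<1$.

\begin{proposition}\label{prop:rep}
For $\Im z>0$, the resolvent $R(z)=(H-z)^{-1}$ satisfies
\[
R_{00}(z)=\frac1{\lambda(V_0-m(z))},\qquad m=\iu\,\frac{1+s}{1-s},\qquad \Im m=\frac{1-|s|^2}{|1-s|^2}.
\]
\end{proposition}
\begin{proof}
Let $v=(I-\omega_{(\Z^d)^\circ}U)^{-1}\e_0$, $\phi=Uv$ and $\psi=\phi-v=2\iu\lambda(T-z-\iu\lambda)^{-1}v$. Then $(T-z)\psi=\iu\lambda(\phi+v)$. For $x\ne0$ we have $v(x)=\omega_x\phi(x)$ and $V_x(1-\omega_x)=-\iu(1+\omega_x)$, so $V_x\psi(x)=-\iu(\phi+v)(x)$. At the origin, $v(0)=1$ and $\phi(0)=s$. Hence $\psi$ is in the domain of $V$, $\psi(0)=s-1$, and
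\[
(H-z)\psi=\lambda\big[\iu(1+s)-V_0(1-s)\big]\e_0 .\qedhere
\]
\end{proof}

\section{Tools for averaging over the disorder}\label{sec:tools}

\subsection{Matrix identities}

\begin{lemma}[Schur complement identity]\label{lem:schur}
Let $\omega=\omega_1+\omega_2$ with disjoint supports, and let $M'$ be the response matrix of $(U_{\omega_1},\omega_2)$. Whenever the inverses exist,
\[
(I-\omega U)^{-1}=(I-\omega_1U)^{-1}(I+M'U_{\omega_1}),\qquad
U_\omega=(U_{\omega_1})_{\omega_2}=U_{\omega_1}+U_{\omega_1}M'U_{\omega_1}.
\]
\end{lemma}
\begin{proof}
Invert $I-\omega U=(I-\omega_2U_{\omega_1})(I-\omega_1U)$.
\end{proof}

The matrix $M'$ is supported on $\supp\omega_2$ and depends only on the compression of $U_{\omega_1}$ to that set. If $U$ is a contraction, so is this compression, by Lemma~\ref{lem:ward}. We can therefore apply Lemma~\ref{lem:avg} below to $M'$ conditionally on $\omega_1$, and we do so without further comment. Direct multiplication also gives
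\begin{equation}\label{eq:diff}
U_\omega-U_{\omega'}=U_\omega(\omega-\omega')U_{\omega'},\qquad
U_\omega-U'_\omega=(I-U\omega)^{-1}(U-U')(I-\omega U')^{-1}.
\end{equation}

\subsection{Consequences of the Cauchy integral formula}

\begin{lemma}[Averaging]\label{lem:avg}
Let $U$ be a contraction. Let $\omega$ have entries $r_xe^{\iu\theta_x}$, with deterministic $r_x\in[0,1]$ and independent uniform angles $\theta_x$. Assume that $\|U\|<1$ or that $\supp\omega$ is finite. Let $K,K_0,K_1,K_2$ be deterministic Hilbert--Schmidt operators.
\begin{enumerate}[(a)]
\item With $D=(I-|\omega|^2)^{1/2}$, both $\E\|D(I-U\omega)^{-1}K\|_F^2$ and $\E\|K(I-\omega U)^{-1}D\|_F^2$ are at most $\|K\|_F^2$.
\item For $0<p<1$, we have $\E\|K_1M_\omega K_2\|_F^p\le C_p\|K_1\|_F^p\|K_2\|_F^p$, where $C_p$ depends only on $p$.
\item If $\Phi$ is continuous and plurisubharmonic with $|\Phi(Y)|\le C(1+\|Y\|_F^{1/2})$, then
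$\E\,\Phi(K_0+K_1M_\omega K_2)\ge\Phi(K_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inverses exist almost surely, since for finite support $\det(I-U\omega)$ is a nonzero polynomial in $\omega$. Fix a vector $\xi$. For $|\zeta|<1$ put
\[
N(\zeta)=(I+\zeta U\omega)(I-\zeta U\omega)^{-1},\qquad h(\zeta)=\langle\xi,N(\zeta)\xi\rangle,\qquad y=(I-\zeta U\omega)^{-1}\xi .
\]
Then $h$ is analytic, $h(0)=\|\xi\|^2$, and
\begin{equation}\label{eq:Reh}
\Re h(\zeta)=\|y\|^2-\|\zeta U\omega y\|^2\ge\|Dy\|^2 .
\end{equation}
The law of $\omega$ is invariant under a common rotation. So for $r<1$ the Cauchy integral formula gives $\E h(r)=\|\xi\|^2$ and $\E h(r)^p=\|\xi\|^{2p}$. Let $r\to1$ and use Fatou's lemma. The first identity, summed over the columns of $K$, gives the first bound in (a). The second bound follows by taking adjoints. Since $\Re h^p\ge\cos(\pi p/2)|h|^p$, polarization gives
\[
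\E|\langle\xi,N(1)\xi'\rangle|^p\le C_p\|\xi\|^p\|\xi'\|^p .
\]

For (b), replace $U$ by a unitary dilation and $\omega$ by $\omega\oplus0$, which leaves $M_\omega$ unchanged. Then $M_\omega=\frac12U^*(N(1)-I)$, so the last display holds for $M_\omega$. Apply it with $\xi=K_1^*g$ and $\xi'=K_2g'$ for independent standard Gaussian vectors $g,g'$, and use $\E_{g,g'}|\langle g,Yg'\rangle|^p\ge c_p\|Y\|_F^p$.

For (c), the sub-mean value inequality in $\zeta$ gives the claim with $r\omega$ in place of $\omega$. Part (b) with $p=3/4$ gives uniform integrability as $r\to1$.
\end{proof}

\subsection{The kernel of the Cayley transform}

From now on, $U=U(E)$ for a real $E$ unless stated otherwise, and $\lambda\ge1$. We write $U(x,0)$ for its convolution kernel.

\begin{lemma}\label{lem:kernel}
Let $u=(E-\iu\lambda)/(E+\iu\lambda)$.
\begin{enumerate}[(a)]
\item We have $\|U-u\|\lesssim\lambda^{-1}$. For every finite difference $\nabla^\alpha$,
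\[
|\nabla^\alpha(U-u)(x,0)|\le C_\alpha\lambda^{-1}(1+|x|)^{-d-|\alpha|}.
\]
\item For integers $R\ge1$ and $R'\ge2R$, we have $\|P_{\Lambda_{R'}^c}UP_{\Lambda_R}\|_1\lesssim\lambda^{-1}(R/R')^{d/2}$. The same holds for $U^*$.
\item There is $c_1(E,\lambda)>0$ such that for all large $R$, some $y\in\Lambda_{R/2}\setminus\Lambda_{R/4}$ has $|U(y,0)|\ge c_1R^{-d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The symbol of $U$ is $F(\widehat T)$, where $F(a)=1+2\iu\lambda/(a-E-\iu\lambda)$. We have $F(0)=u$ and $|F^{(n)}|\le2\,n!\,\lambda^{-n}$ on $\R$. Lemma~\ref{lem:symbol} gives $|\partial^\alpha(F(\widehat T)-u)|\le C_\alpha\lambda^{-1}|k|^{-|\alpha|}$. Decompose this function smoothly into pieces supported where $|k|\asymp2^{-j}$. Integrating by parts, the $j$th piece contributes $O(\lambda^{-1}2^{-j(d+|\alpha|)}(1+2^{-j}|x|)^{-n})$ for any $n$. Sum over $j\geq0$.

(b) For $y\notin\Lambda_{R'}$, multiply $x\mapsto(U-u)(y,x)$ by a smooth cutoff at scale $R$ that equals one on $\Lambda_R$ and is supported in $\Lambda_{3R/2}$. Expand the product in a discrete Fourier series $\sum_mc_m(y)e^{2\pi\iu m\cdot x/(4R)}$. By (a) and summation by parts, $|c_m(y)|\lesssim\lambda^{-1}|y|^{-d}(1+|m|)^{-d-1}$. Each $m$ gives a rank-one operator of norm $O(\lambda^{-1}(R/R')^{d/2}(1+|m|)^{-d-1})$, and these norms are summable.

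(c) Let $U_\infty$ be the inverse Fourier transform on $\R^d$ of $F(\tau+\tau_0(0))$. This function is bounded, and it is nonconstant because $F$ is injective. So $U_\infty$ is not supported at the origin. By homogeneity, some smooth $\psi$ supported in $\{1/4<|x|_\infty<1/2\}$ has $U_\infty(\psi)\ne0$. Poisson summation and dominated convergence give $\sum_yU(y,0)\psi(y/R)\to U_\infty(\psi)$. The sum has $O(R^d)$ terms.
\end{proof}

\subsection{Transmission bounds}

For finite sets $A\subset B$, the \emph{transmission matrix} of $(A,B)$ is $P_{B^c}U_{B\setminus A}P_A$. Define
\[
g(A,B)=\|P_{B^c}U_{B\setminus A}P_A\|_F,\qquad f(A,B)=\E\,g(A,B)^{1/2}.
\]

\begin{theorem}[Transmission bounds]\label{thm:trans}
There is $\lambda_1=\lambda_1(T)$ such that the following hold for all $\lambda\ge\lambda_1$ and $E\in\R$. They also hold with $U^*$ in place of $U$.
\begin{enumerate}[(a)]
\item For $\eps>0$ and positive integers $R,R'$ with $R'-R\ge\max(\eps R,5)$, we have $f(\Lambda_R,\Lambda_{R'})\le C_\eps\lambda^{-1/2}$.
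\item As $R\to\infty$, $f(\{0\},\Lambda_R)\to0$.
\end{enumerate}
\end{theorem}

Part (a) says that an annulus of fixed shape conducts poorly, uniformly in its size. The proof is in Section~\ref{sec:trans}.

\section{Proof of singular continuity}\label{sec:proof}

Define
\[
Z(E)=1+\limsup_{\eta\downarrow0}\frac{1-|s(E+\iu\eta)|^2}{\eta}.
\]

\begin{proposition}\label{prop:fixed}
There is $\lambda_0=\lambda_0(T)$ such that for $\lambda\ge\lambda_0$ and every $E\in\R$:
\begin{enumerate}[(a)]
\item $|s(E+\iu\eta)|\to1$ in probability as $\eta\downarrow0$;
\item $Z(E)=\infty$ almost surely.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be the spectral measure of $\e_0$. By Proposition~\ref{prop:rep}, if $R_{00}(E+\iu0)$ is finite with positive imaginary part, then $|s(E+\iu0)|<1$. Part (a) and Fubini's theorem show that $\mu$ is almost surely singular.

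If $\mu(\{E\})>0$, then $|R_{00}(E+\iu\eta)|\ge\mu(\{E\})/\eta$. Hence $1-|s|^2\le4\Im m=O(\eta)$, and $Z(E)<\infty$. The set $\{E:Z(E)<\infty\}$ does not depend on $V_0$, and by (b) it almost surely has Lebesgue measure zero. The average of $R_{00}$ over $V_0$ is $(s-1)/(2\iu\lambda)$. This is bounded, so the average of $\mu$ over $V_0$ is absolutely continuous. Thus $\mu$ almost surely has no atoms. By stationarity, the spectral measures of all $\e_x$ are singular continuous.

Averaging over the remaining sites gives Lloyd's formula $\E R_{00}(z)=(T-z-\iu\lambda)^{-1}_{00}$. So $\E\mu$ has an everywhere positive density, and by ergodicity the spectrum is $\R$.
\end{proof}

In the rest of this section we fix $E$ and $\lambda\geq\lambda_1$, and constants may depend on both. Put $R_j=4^j$, $B_0=\{0\}$, and $B_j=\Lambda_{R_j}$ for $j\ge1$. Let $\cF_j$ be generated by the phases in $B_j^\circ$. Define
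\[
v_j=(I-\omega_{B_j^\circ}U)^{-1}\e_0,\qquad Q_j=\sum_xv_j(x),\qquad \Gamma_j=\|P_{B_j^c}Uv_j\|^2,\qquad \Theta_j=R_j^d\,\Gamma_j .
\]
The vector $v_j$ is supported on $B_j$, and $Q_j$ is the row sum (of the transposed resolvent) that we follow. We call $\Gamma_j$ the \emph{width}. The quantity $\Theta_j$ is Thouless's ratio of width to level spacing \cite{Tho74}. By Lemma~\ref{lem:ward},
\[
\Gamma_j=g(\{0\},B_j)^2=1-|U_{B_j^\circ}(0,0)|^2 .
\]

\subsection{Absence of absolutely continuous spectrum}

Let $U$ be any contraction, and let $\omega_1,\omega_2$ have disjoint supports that avoid the origin. The function $\zeta\mapsto U_{\omega_1+\zeta\omega_2}(0,0)$ is analytic and bounded by one in the unit disc. So if $\omega_2$ is as in Lemma~\ref{lem:avg},
\begin{equation}\label{eq:super}
\E\big[1-|U_{\omega_1+\omega_2}(0,0)|^2\,\big|\,\omega_1\big]\le1-|U_{\omega_1}(0,0)|^2 .
\end{equation}
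Apply this to $U(E+\iu\eta)$, with $\omega_1=\omega_{B_j^\circ}$ and $\omega_2=\omega_{B_j^c}$. Bounded convergence gives
\[
\limsup_{\eta\downarrow0}\E\big[1-|s(E+\iu\eta)|^2\big]\le\E\Gamma_j .
\]
The right side tends to zero by Theorem~\ref{thm:trans}(b). This proves Proposition~\ref{prop:fixed}(a).

\subsection{Bounding the widths}

We next show that if $Z=Z(E)$ is finite, then the width cannot be much larger than the level spacing.

\begin{lemma}\label{lem:width}
For $j\ge3$ and $t\ge1$, we have $\P\{\Theta_j>tZ\}\lesssim t^{-1/12}$.
\end{lemma}
\begin{proof}
Let $A=B_{j-1}$, $B=\Lambda_{2R_{j-1}}$, $t\ge4$ and $r=1-t^4/|A|$. It suffices to show that $\Theta_j\lesssim t^6Z$ outside an event of probability $O(t^{-1/2})$. This is trivial if $r\le0$, because $\Gamma_j\le1\le Z$. Assume $r>0$.

\emph{Step 1: with damping on $A$, little flux leaves $B$.}
Let $\widetilde\omega=r\omega_A+\omega_{B\setminus A}$. For $x\in A$, let $U^x$ be the dressed matrix for $\widetilde\omega$ with its entry at $x$ set to zero. Put
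\[
s^x=U^x(x,x),\qquad \gamma^x=\|P_{B^c}U^x\e_x\|^2+\|P_{B^c}(U^x)^*\e_x\|^2 .
\]
By Lemma~\ref{lem:schur}, row $x$ and column $x$ of $U_{\widetilde\omega}$ are those of $U^x$ divided by $1-r\omega_xs^x$. The average of $|1-r\omega_xs^x|^{-2}$ over $\omega_x$ is $(1-r^2|s^x|^2)^{-1}$. Writing $\E_A$ for the average over the phases in $A$, we get
\[
\sum_{x\in A}\E_A\frac{\gamma^x}{1-r^2|s^x|^2}
=\E_A\Big[\|P_{B^c}U_{\widetilde\omega}P_A\|_F^2+\|P_AU_{\widetilde\omega}P_{B^c}\|_F^2\Big]
\le\frac{g(A,B)^2+g_*(A,B)^2}{1-r^2}.
\]
Here $g_*$ is $g$ for the pair $(U^*,\overline\omega)$. For the inequality, write $P_{B^c}U_{\widetilde\omega}P_A=Y(I-r\omega_AU')^{-1}$, where $Y$ is the transmission matrix of $(A,B)$ and $U'$ is the compression of $U_{B\setminus A}$ to $A$, and apply Lemma~\ref{lem:avg}(a). The other block is treated in the same way.

By Jensen's inequality and Theorem~\ref{thm:trans}(a), some deterministic $x\in A$ satisfies
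$\E(\gamma^x/(1-r^2|s^x|^2))^{1/4}\lesssim t^{-1}$. Translate $A$ and $B$ so that this site is the origin. We still have $B\subset B_j$. Outside probability $O(t^{-1/2})$,
\begin{equation}\label{eq:step1}
\gamma^0\le2t^{-2}\big[(1-r)+(1-|s^0|)\big].
\end{equation}

\emph{Step 2: comparison with the infinite system.}
In this step, first replace $U$ by $U(z)$ with $z=E+\iu\eta$. Let $\omega^\circ=\omega_{(\Z^d)^\circ}$, $\omega'=r\omega_{A^\circ}+\omega_{A^c}$ and $s'=U_{\omega'}(0,0)$. Lemma~\ref{lem:ward} and \eqref{eq:strict} give
\[
\|(U_{\omega^\circ})^*\e_0\|^2\lesssim\frac{1-|s(z)|^2}{\eta},\qquad
(1-r)\|P_{A^\circ}U_{\omega'}\e_0\|^2\le2(1-|s'|).
\]
By the first identity in \eqref{eq:diff} and the Cauchy--Schwarz inequality,
\[
|s(z)-s'|\le\tfrac12(1-|s'|)+C(1-r)\frac{1-|s(z)|^2}{\eta}.
\]
Consequently $1-|s'|\le2(1-|s(z)|)+2C(1-r)(1-|s(z)|^2)/\eta$.

We obtain $s'$ from $s^0$ by revealing $B^c$. So Lemma~\ref{lem:avg}(b) gives $|s'-s^0|\le t\gamma^0$ outside probability $O(t^{-1/2})$, uniformly in $\eta$. Fix a sequence $\eta\downarrow0$. By Fatou's lemma, this bound holds infinitely often outside probability $O(t^{-1/2})$. Also, $s^0$ and $\gamma^0$ converge almost surely to their values at $E$. Hence, at $E$ and outside probability $O(t^{-1/2})$,
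\[
1-|s^0|\le t\gamma^0+2C(1-r)Z .
\]
Together with \eqref{eq:step1}, this gives $1-|s^0|^2\lesssim(1-r)Z=t^4Z/|A|$.

\emph{Step 3: removing the damping.}
Let $S(\zeta)$ be the $(0,0)$ entry of the dressed matrix for $\zeta\omega_{A^\circ}+\omega_{B\setminus A}$, so that $S(r)=s^0$. Then $G=1-|S|^2$ is bounded, nonnegative and superharmonic in the disc. Partition the circle into arcs of length comparable to $1-r$. For $e^{\iu\theta}$ in a given arc, the Poisson formula bounds $G(re^{\iu\theta})$ below by a constant times the mean of $G$ on that arc. By Markov's inequality on each arc, the set of $\theta$ with $G(e^{\iu\theta})>tG(re^{\iu\theta})$ has measure $O(1/t)$. Rotation invariance gives $\P\{G(1)>tG(r)\}\lesssim1/t$.

Finally, $\P\{\Gamma_j>tG(1)\}\le1/t$ by \eqref{eq:super}. Thus $\Gamma_j\lesssim t^6Z/|A|$ outside probability $O(t^{-1/2})$.
\end{proof}

\subsection{Bounding the row sums}

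Let $L$ be a large integer, and define the stopping time
\[
\sigma=\inf\{j\geq0:\Theta_j>e^{\sqrt L}\}.
\]

\begin{lemma}\label{lem:incr}
Let $K$ be a deterministic linear map from $\ell^2(B_j)$ to a Hilbert space, and let $\kappa=\max_{x\in B_j}\|K\e_x\|$. For $i<i'\le j$,
\begin{equation}\label{eq:onestep}
\E\big[\|K(v_{i'}-v_i)\|^{1/2};\ \sigma>i\big]\lesssim\kappa^{1/2}\big(4^{d(i'-i)}e^{\sqrt L}\big)^{1/4}.
\end{equation}
Consequently,
\begin{equation}\label{eq:maxrow}
\E\max_{i\le j\wedge\sigma}\|K(v_i-\e_0)\|^{1/2}\lesssim j\,\kappa^{1/2}e^{\sqrt L/4}.
\end{equation}
\end{lemma}
\begin{proof}
Let $D=B_{i'}\setminus B_i$. Lemma~\ref{lem:schur} gives
\begin{equation}\label{eq:vdiff}
v_{i'}-v_i=(I-\omega_{B_i^\circ}U)^{-1}P_D\,M'\,P_DUv_i .
\end{equation}
Put $K_1=K(I-\omega_{B_i^\circ}U)^{-1}P_D$. By Lemma~\ref{lem:avg}(b),
\[
\E\big[\|K(v_{i'}-v_i)\|^{1/2}\,\big|\,\cF_i\big]\lesssim\|K_1\|_F^{1/2}\,\Gamma_i^{1/4}.
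\]
Only the columns of $K$ in $B_{i'}$ enter $K_1$, so Lemma~\ref{lem:avg}(a) gives $\E\|K_1\|_F^2\le\kappa^2|B_{i'}|$. This proves \eqref{eq:onestep}. Summing it over $i$ with $i'=i+1$ proves \eqref{eq:maxrow}.
\end{proof}

\subsection{The total sum of a distant cube}

\begin{lemma}\label{lem:noise}
There is $\lambda_0\ge\lambda_1$, depending only on $T$, with the following property. For $\lambda\ge\lambda_0$ and $E\in\R$ there are $c_0\in(0,1/2)$ and, for all large $j$, deterministic cubes $A_j\subset B_j\setminus\Lambda_{R_j/8}$ such that
\[
\chi_j:=\langle\one_{A_j},M_{A_j}U\e_0\rangle\qquad\text{satisfies}\qquad\P\{|\chi_j|\ge2c_0\}\ge\tfrac12 .
\]
\end{lemma}
\begin{proof}
Let $A$ be a sufficiently large cube and $\xi=\one_A/\sqrt{|A|}$. We first show, with constants depending only on $T$, that for large $\lambda$
\begin{equation}\label{eq:total}
\P\big\{|\langle\xi,M_A\xi\rangle|\ge\tfrac18\big\}\ge\tfrac34 .
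\end{equation}
Since $U$ is unitary, the identity in \eqref{eq:Reh} at $\zeta=1$ reads
\begin{equation}\label{eq:leak}
1+2\Re\langle\xi,UM_A\xi\rangle=\|P_{A^c}(I-U\omega_A)^{-1}\xi\|^2 .
\end{equation}
Let $A'$ be the concentric cube obtained by shrinking $A$ by the factor $1-\eps$. Write $\xi=\xi'+\xi''$ with $\xi'=P_{A'}\xi$. By Lemma~\ref{lem:avg}(a),
\[
\E\|P_{A^c}(I-U\omega_A)^{-1}\xi''\|^2\le\|\xi''\|^2\lesssim\eps .
\]
By Lemma~\ref{lem:schur},
\[
P_{A^c}(I-U\omega_A)^{-1}\xi'=P_{A^c}U_A\,\omega_{A'}\xi'=P_{A^c}U_{A\setminus A'}P_{A'}M'\xi',
\]
where $M'$ is the response matrix of $(U_{A\setminus A'},\omega_{A'})$. By Lemma~\ref{lem:avg}(b) and Theorem~\ref{thm:trans}(a), the norm of this vector has $\frac12$-moment at most $C_\eps\lambda^{-1/2}$. Lemmas~\ref{lem:avg}(b) and~\ref{lem:kernel}(a) also give $\E|\langle\xi,(U-u)M_A\xi\rangle|^{1/2}\lesssim\lambda^{-1/2}$.

Choose $\eps$ small and then $\lambda_0$ large. With probability at least $3/4$, the right side of \eqref{eq:leak} is at most $1/2$ and $|\langle\xi,(U-u)M_A\xi\rangle|\le1/8$. The first bound gives $|\langle\xi,UM_A\xi\rangle|\ge1/4$. Since $|u|=1$, this proves \eqref{eq:total}.

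Now take $y$ from Lemma~\ref{lem:kernel}(c) with $R=R_j$. Let $A=A_j=y+\Lambda_{\theta R}$, where $\theta\le1/8$. By Lemma~\ref{lem:kernel}(a), $P_AU\e_0=U(y,0)\one_A+w$ with $\|w\|\lesssim\theta R^{-d}\sqrt{|A|}$. Hence
\[
\chi_j=U(y,0)\,|A|\,\langle\xi,M_A\xi\rangle+\sqrt{|A|}\,\langle\xi,M_Aw\rangle .
\]
If $\theta=\theta(E,\lambda)$ is small, Lemma~\ref{lem:avg}(b) bounds the last term by $c_1R^{-d}|A|/16$ with probability at least $3/4$. With \eqref{eq:total}, we get $|\chi_j|\ge c_1\theta^d/16$ with probability at least $1/2$.
\end{proof}

We now show that revealing such a cube multiplies the row sum by approximately $1+\chi$. Let $Q_j'$ be defined like $Q_j$, but with $B_j^\circ\cup A_{j+2L}$ revealed.

\begin{lemma}\label{lem:factor}
As $L\to\infty$, uniformly in $1\le j\le3L^4$,
\[
\P\big\{\sigma>j,\ |Q_j'-Q_j(1+\chi_{j+2L})|>c_0e^{-L}\big\}\to0 .
\]
\end{lemma}
\begin{proof}
Write $A=A_{j+2L}$, $B=B_j$, $R=R_j$ and $R'=R_{j+2L}=16^LR$. We write $Y\prec a$ if, for each $\delta>0$, $\P\{\sigma>j,\ |Y|>ae^{\delta L}\}\to0$ uniformly in $j$. This relation is preserved by products.

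Let $M'$ be the response matrix of $(U_A,\omega_{B^\circ})$. Define
\[
v'=(I-\omega_{B^\circ}U_A)^{-1}\e_0,\qquad w^\top=\one_B^\top+\one_A^\top M_AUP_B .
\]
Lemma~\ref{lem:schur}, with $A$ revealed first, gives $Q_j'=w^\top v'$. The resolvent identity gives $v'-v_j=M'UM_AUv_j$. Therefore
\[
Q_j'-Q_j(1+\chi_{j+2L})=\underbrace{\one_A^\top M_AU(v_j-Q_j\e_0)}_{\mathrm{(I)}}+\underbrace{w^\top M'(P_BUP_A)M_AUv_j}_{\mathrm{(II)}} .
\]

For (I), define $K$ on $\ell^2(B)$ by $K\e_x=P_AU(\e_x-\e_0)$. Then $K\e_0=0$ and $Kv_j=P_AU(v_j-Q_j\e_0)$. Lemma~\ref{lem:kernel}(a) gives $\kappa\lesssim R\,(R')^{-d/2-1}$, and \eqref{eq:maxrow} gives $\|Kv_j\|\prec\kappa$. Applying Lemma~\ref{lem:avg}(b) conditionally on $\cF_j$, we get
\[
\mathrm{(I)}\prec|A|^{1/2}\kappa\lesssim16^{-L}.
\]

For (II), Lemma~\ref{lem:kernel}(b) gives a deterministic factorization $P_BUP_A=K_1K_2$ with $\|K_1\|_F\|K_2\|_F\lesssim(R/R')^{d/2}$. Three applications of Lemma~\ref{lem:avg}(b) give
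\begin{gather*}
\|w\|\prec R^{d/2}+|A|^{1/2}\|P_AUP_B\|_F\lesssim R^{d/2},\\
\|w^\top M'K_1\|\prec R^{d/2}\|K_1\|_F,\qquad
\|K_2M_AUv_j\|\prec R^{-d/2}\|K_2\|_F .
\end{gather*}
The second is conditional on $\omega_A$. The third is conditional on $\cF_j$, and uses $\|P_AUv_j\|^2\le\Gamma_j\le R^{-d}e^{\sqrt L}$ on $\{\sigma>j\}$. Thus $\mathrm{(II)}\prec(R/R')^{d/2}\le4^{-L}$. The lemma follows because $4>e$.
\end{proof}

\subsection{Absence of eigenvalues}

We prove Proposition~\ref{prop:fixed}(b), with $\lambda_0$ from Lemma~\ref{lem:noise}. Suppose that $\P\{Z<\infty\}>0$, and let $\eps=(100d)^{-2}$. By L\'evy's zero--one law, there are $j_0\geq1$ and an event $\mathcal A\in\cF_{j_0}$ of positive probability such that $\P'=\P\{\cdot\mid\mathcal A\}$ satisfies $\P'\{Z=\infty\}\le\eps$. The density of $\P'$ is bounded, and conditional laws given $\cF_j$ are unchanged for $j\ge j_0$.

Keep $\mathcal A$ fixed and let $L\to\infty$. Put $n=L^3$, $j_i=j_0+2Li$ and $J=j_n$. Define
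\[
\iota=\inf\{i\ge0:\ \sigma\le j_i\ \text{ or }\ |Q_{j_i}|<e^{-L}\},\qquad Q_*=Q_{j_{\iota\wedge n}} .
\]
Apply Lemma~\ref{lem:width} with $t=e^{\sqrt L/2}$ and take a union bound over $j\le J$. This gives
\begin{equation}\label{eq:survive}
\P'\{\sigma\le J\}\le\P'\{Z>e^{\sqrt L/2}\}+o(1)\le\eps+o(1).
\end{equation}

\emph{Step 1: the stopped row sum is not too large.}
Summing \eqref{eq:onestep} over the $n$ steps, with $K=\one^\top$, gives $\E'|Q_*|^{1/2}\le e^{dL}$ for large $L$. Hence $\P'\{\log|Q_*|>2dL+t\}\le e^{-t/2}$, and for large $L$,
\begin{equation}\label{eq:upper}
\E'(\log^+|Q_*|)^2\le9d^2L^2 .
\end{equation}
On $\{\sigma>J\}$, the bound \eqref{eq:maxrow} gives the better estimate $\E'[\log^+|Q_*|;\sigma>J]=o(L)$. On the complement, we use \eqref{eq:survive}, \eqref{eq:upper} and the Cauchy--Schwarz inequality. Together,
\begin{equation}\label{eq:logplus}
\E'\log^+|Q_*|\le\big(3d\sqrt\eps+o(1)\big)L=(0.03+o(1))L .
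\end{equation}

\emph{Step 2: the row sum is not screened.}
By \eqref{eq:vdiff} and Lemma~\ref{lem:avg}(c), the process $\max(\log|Q_{j_i}|,-L)$ is a submartingale. Also $Q_{j_0}\neq0$ almost surely, since it is a rational function of the phases that equals $1$ at $\omega=0$. Optional stopping gives
\[
\E'\log^+|Q_*|-L\,\P'\{|Q_*|<e^{-L}\}\ \ge\ \E'\max(\log|Q_{j_0}|,-L)\ \ge\ -o(L).
\]
By \eqref{eq:logplus}, $\P'\{|Q_*|<e^{-L}\}\le0.03+o(1)$. With \eqref{eq:survive}, for large $L$,
\begin{equation}\label{eq:alive}
\P'\{\iota>n\}\ge\tfrac12 .
\end{equation}

\emph{Step 3: every step adds a fixed amount of fluctuation.}
The function $\Phi(q)=(\log^+(e^{2L}|q|))^2$ is subharmonic, and $\Delta\Phi=2|q|^{-2}$ for $|q|>e^{-2L}$. Fix a smooth $b:\mathbb C\to[0,1]$ supported in $\{|q-1|<c_0\}$, with $b(1)=1$. Let $c=1/(2\|\Delta b\|_\infty)$. If $|Q|\ge e^{-L}$, then $\Delta\Phi\ge\frac89|Q|^{-2}$ on the support of $b(\cdot/Q)$. So $q\mapsto\Phi(q)+c\,b(q/Q)$ is still subharmonic.

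Condition on $\cF_{j_i}$, on the event $\{\iota>i\}$. Apply Lemma~\ref{lem:avg}(c) to this function with $Q=Q_{j_i}$ while revealing $A_{j_{i+1}}$. Then apply it to $\Phi$ while revealing the rest of $B_{j_{i+1}}^\circ$. We obtain
\[
\E\big[\Phi(Q_{j_{i+1}})\,\big|\,\cF_{j_i}\big]\ge\E\big[\Phi(Q'_{j_i})\,\big|\,\cF_{j_i}\big]\ge\Phi(Q_{j_i})+c\,\P\big\{|Q'_{j_i}-Q_{j_i}|\ge c_0|Q_{j_i}|\,\big|\,\cF_{j_i}\big\}.
\]
The variable $\chi_{j_{i+1}}$ is independent of $\cF_{j_i}$. By Lemma~\ref{lem:noise}, Lemma~\ref{lem:factor} and \eqref{eq:alive}, uniformly in $i<n$,
\[
\P'\big\{\iota>i,\ |Q'_{j_i}-Q_{j_i}|\ge c_0|Q_{j_i}|\big\}\ge\tfrac14-o(1).
\]
Summing over $i$ gives $\E'\Phi(Q_*)\ge cL^3/5$ for large $L$. But \eqref{eq:upper} gives $\E'\Phi(Q_*)=O(L^2)$. This contradiction proves Proposition~\ref{prop:fixed}(b).\qed

\section{Proof of transmission bounds}\label{sec:trans}

Here we prove Theorem~\ref{thm:trans}. Constants again depend only on $T$. We use only that $U$ is a unitary convolution satisfying Lemma~\ref{lem:kernel}(a) and (b), so the proof also applies to $U^*$.

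\subsection{Monotonicity and covering}

\begin{lemma}\label{lem:cover}
If $A'\subset A\subset B\subset B'$, then $f(A',B')\le f(A,B)$. If $A=\bigcup_iA_i$, then $f(A,B)\le\sum_if(A_i,B)$.
\end{lemma}
\begin{proof}
Let $Y$ be the transmission matrix of $(A,B)$. Let $U'$ and $U''$ be the compressions of $U_{B\setminus A}$ to $B^c$ and to $A$. By Lemma~\ref{lem:schur}, the transmission matrices of $(A,B')$ and $(A',B)$ are
\[
P_{(B')^c}(I-U'\omega_{B'\setminus B})^{-1}Y\qquad\text{and}\qquad Y(I-\omega_{A\setminus A'}U'')^{-1}P_{A'} .
\]
By Lemma~\ref{lem:avg}(a), each has conditional mean square norm at most $\|Y\|_F^2$. Jensen's inequality gives monotonicity in each argument.

For the second claim, $\|Y\|_F^{1/2}\le\sum_i\|YP_{A_i}\|_F^{1/2}$. Revealing $A\setminus A_i$ and applying Lemma~\ref{lem:avg}(c) to $\|\cdot\|_F^{1/2}$ gives $\E\|YP_{A_i}\|_F^{1/2}\le f(A_i,B)$.
\end{proof}

Write $f_r=f(\Lambda_r,\Lambda_{5r})$. Cover $\Lambda_R$ by translates of $\Lambda_r$ with centers in $\Lambda_R$. The lemma gives
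\begin{equation}\label{eq:cover}
f(\Lambda_R,\Lambda_{R'})\lesssim(1+R/r)^df_r\qquad\text{if }R'-R\ge5r .
\end{equation}

\subsection{Two annuli in series}

\begin{lemma}\label{lem:series}
Let $A\subset S\subset S'\subset B$ be finite. Put $K=P_{(S')^c}UP_S+P_SUP_{(S')^c}$ and $\delta=(2\|K\|_1)^{1/2}$. Then
\[
f(A,B)\le C\big(f(A,S)+\delta\big)\big(f(S',B)+\delta\big)+\delta .
\]
\end{lemma}
\begin{proof}
We first remove the direct hops between $S$ and $(S')^c$. Set
\[
W=(I+|K^*|)^{-1/2}(U-K)(I+|K|)^{-1/2}.
\]
This is a contraction, because
\[
|\langle\xi,(U-K)\xi'\rangle|\le\|\xi\|\|\xi'\|+\big\||K^*|^{1/2}\xi\big\|\,\big\||K|^{1/2}\xi'\big\|
\le\big\|(I+|K^*|)^{1/2}\xi\big\|\,\big\|(I+|K|)^{1/2}\xi'\big\| .
\]
Both $|K|$ and $|K^*|$ are block diagonal for the partition into $S$, $D=S'\setminus S$ and $(S')^c$. So $W$ has no entries between $S$ and $(S')^c$. The inequality $1-(1+x)^{-1/2}\le x/2$ gives $\|U-W\|_1\le2\|K\|_1$.

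Let $f^W$ denote $f$ with $W$ in place of $U$. Insert the singular value decomposition of $U-W$ into the second identity in \eqref{eq:diff}. Apply the Cauchy--Schwarz inequality and Lemma~\ref{lem:avg}(a) to each rank-one term. For any finite set $X$, this gives
\[
\E\|P_{X^c}(U_X-W_X)P_{X^c}\|_F\le\|U-W\|_1 .
\]
Hence $|f-f^W|\le\delta$ for every pair of sets.

For $W$, first reveal $S\setminus A$ and $B\setminus S'$. These sets are not coupled, so their response matrix is a direct sum. The resulting dressed matrix has zero block from $A$ to $B^c$. Its block from $A$ to $D$ is $Y_1=P_DW_{S\setminus A}P_A$, and its block from $D$ to $B^c$ is $Y_2=P_{B^c}W_{B\setminus S'}P_D$. The matrices $Y_1$ and $Y_2$ are independent. They are submatrices of the transmission matrices of $(A,S)$ and $(S',B)$ for $W$.

After revealing $D$, Lemma~\ref{lem:schur} shows that the transmission matrix of $(A,B)$ is $Y_2M'Y_1$. Lemma~\ref{lem:avg}(b) gives $f^W(A,B)\le Cf^W(A,S)f^W(S',B)$, which proves the lemma.
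\end{proof}

\subsection{Induction over scales}

At the first scale, the transmission matrix of $(\Lambda_1,\Lambda_5)$ is
\[
P_{\Lambda_5^c}UP_{\Lambda_5}\,(I+M_{\Lambda_5\setminus\Lambda_1}U)P_{\Lambda_1}.
\]
We have $\|P_{\Lambda_5^c}UP_{\Lambda_5}\|_F\lesssim\|U-u\|\lesssim\lambda^{-1}$. So Lemma~\ref{lem:avg}(b) gives $f_1\lesssim\lambda^{-1/2}$.

Let $R=8r$, and apply Lemma~\ref{lem:series} to $\Lambda_R\subset\Lambda_{2R}\subset\Lambda_{4R}\subset\Lambda_{5R}$. Lemma~\ref{lem:kernel}(b) gives $\delta\lesssim\lambda^{-1/2}$. By \eqref{eq:cover}, both $f(\Lambda_R,\Lambda_{2R})$ and $f(\Lambda_{4R},\Lambda_{5R})$ are $O(f_r)$. Thus, for a constant $C_1$,
\[
f_1\le C_1\lambda^{-1/2},\qquad f_{8r}\le C_1f_r^2+C_1\lambda^{-1/2}.
\]
If $\lambda^{1/2}\ge4C_1^2$, induction gives $f_{8^k}\le2C_1\lambda^{-1/2}$ for all $k$. Part (a) follows from \eqref{eq:cover}, with the largest $r=8^k$ such that $5r\le R'-R$.

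For (b), put $F(m)=\sup_{R\ge1}f(\Lambda_R,\Lambda_{mR})$ for integers $m\ge6$. By (a), $F(m)\lesssim\lambda^{-1/2}$. Apply Lemma~\ref{lem:series} to the cubes of radii $R$, $mR$, $m^2R$ and $m^3R$. Here $\delta\le\delta_m:=C\lambda^{-1/2}m^{-d/4}$, by Lemma~\ref{lem:kernel}(b). For large $\lambda$,
\[
F(m^3)\le C\big(F(m)+\delta_m\big)^2+\delta_m\le\tfrac12F(m)+\tfrac32\delta_m .
\]
So $F(m)\to0$ along $m=6^{3^k}$. By Lemma~\ref{lem:cover}, $f(\{0\},\Lambda_R)\le F(m)$ for all $R\ge m$. This proves (b).\qed

\end{document}
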